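\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\epsilon}

\title[Self-shrinking rational homology spheres]{Examples of compact embedded self-shrinking rational homology spheres in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many compact embedded self-shrinkers in $\R^4$ which are rational homology spheres and are not diffeomorphic to $\Sp^3$. For any given field, they can be chosen to have the homology of $\Sp^3$ over that field. By Brendle's theorem, a compact embedded self-shrinker in $\R^3$ with the homology of a sphere over some field is round. This statement therefore fails one dimension higher. The same manifolds occur as $\lambda$-hypersurfaces for small $|\lambda|$.
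\end{abstract}

\maketitle

\section{Introduction}

Let $X$, $\nu$ and $H$ be the position vector, the inward unit normal and the mean curvature of a hypersurface $\Sigma^n\subset\R^{n+1}$. Following Cheng and Wei \cite{CW}, we call $\Sigma$ a $\lambda$-hypersurface when
\begin{equation}\label{eq:main}
H+\langle X,\nu\rangle=\lambda
\end{equation}
for a constant $\lambda$. The solutions with $\lambda=0$ are the self-shrinkers. They are the critical points of the Gaussian area $\int_\Sigma e^{-|X|^2/2}$, and they model the singularities of mean curvature flow.

We begin with the known compact embedded examples. Besides the round sphere, they include
\begin{itemize}
\item Angenent's self-shrinkers $\Sp^1\times\Sp^{n-1}$ \cite{A},
\item the self-shrinkers $\Sp^1\times N$ of McGrath \cite{Mc} and Riedler \cite{R}, where $N$ is a suitable isoparametric hypersurface of $\Sp^n$,
\item surfaces of positive genus in $\R^3$, such as Palasek's torus without rotational symmetry \cite{Pa}.
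\end{itemize}
All of these have positive first Betti number. For $\lambda\ne0$ the situation is different. Cheng, Lai and Wei found non-round embedded $\lambda$-spheres for $-2/\sqrt{n+2}<\lambda<0$ in \cite{CLW1}, and for $\lambda\ge4\sqrt{(n-1)/5}$ in \cite{CLW2}.

We turn to rigidity. By Huisken \cite{H}, the round sphere is the only compact embedded mean convex self-shrinker. By Kleene and M{\o}ller \cite{KM} and Perdomo and Wei \cite{PW}, the only compact embedded self-shrinkers of revolution are the round sphere and Angenent's example. Brendle \cite{B} obtained rigidity from topology alone: a compact embedded self-shrinker in $\R^3$ with $b_1=0$ is round. The question of what remains of this theorem in higher dimensions is raised in both \cite{CLW1} and \cite{CLW2}, in the form of the conjecture that embedded self-shrinking spheres are round.

In this paper we show that in $\R^4$ the Betti numbers no longer detect the round sphere.

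\begin{theorem}\label{thm}
There is an integer $m_0$ with the following property. For every even $m\ge m_0$ and every integer $q\ge q_0(m)$, there is a compact connected embedded self-shrinker $\Sigma_{m,q}\subset\R^4=\mathbb C^2$ with
\[
H_1(\Sigma_{m,q};\Z)\cong(\Z/q)^m .
\]
It is invariant under the action $(z_1,z_2)\mapsto(e^{i\vartheta}z_1,e^{iq\vartheta}z_2)$, whose orbits form a Seifert fibration over $\Sp^2$ with $m+1$ exceptional fibers of order $q$. For fixed $m$, the diameter and the Gaussian area of $\Sigma_{m,q}$ are bounded independently of $q$. For $|\lambda|<\lambda_0(m,q)$ there is also an embedded $\lambda$-hypersurface diffeomorphic to $\Sigma_{m,q}$.
\end{theorem}

\begin{remark}
If $q$ is invertible in a field $\mathbb F$, then $\Sigma_{m,q}$ has the $\mathbb F$-homology of $\Sp^3$. So for every field, including $\mathbb Q$ and $\Z/2$, infinitely many homotopy types of $\mathbb F$-homology spheres occur as embedded self-shrinkers in $\R^4$. To our knowledge, these are the first non-round compact embedded self-shrinkers in $\R^4$ with $b_1=0$.
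\end{remark}

\begin{remark}
In $\R^3$, embedded self-shrinkers of bounded genus and area growth form a smoothly compact set \cite{CM}. Letting $q\to\infty$ shows that there is no such theorem in $\R^4$ for homology spheres over a field, even with bounds on the diameter and the Gaussian area.
\end{remark}

\begin{remark}
The manifolds $\Sigma_{m,q}$ have infinite fundamental group. Theorem \ref{thm} therefore does not decide whether an embedded self-shrinker \emph{diffeomorphic} to $\Sp^3$ must be round. It shows that a proof cannot rest only on homology with coefficients in a given field.
\end{remark}

The proof has two steps. We first use a shooting argument to find four torus-invariant pieces of self-shrinkers which meet along a torus, and which are in equilibrium when counted with multiplicities $1,1,m,m$. We then replace the singular torus by one of Karcher's saddle towers \cite{K}, wound along the torus knots of type $(1,q)$. Only one period of the tower appears in the orbit space, so the orbit space has genus zero.

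Desingularization by Scherk's tower was applied to self-shrinkers by Kapouleas, Kleene and M{\o}ller \cite{KKM} and by Nguyen \cite{N}. Foscolo and Trinca \cite{FT} glued a Scherk surface along a short circle fiber in a hyperk\"ahler manifold. Circle actions were recently combined with min-max theory to produce minimal hypersurfaces in $\Sp^4$, including Seifert fibered ones \cite{WWZ,W}.

\section{Preliminaries}

Write $z_1=xe^{i\theta_1}$ and $z_2=ye^{i\theta_2}$, and put
\[
Q=\{(x,y):x,y>0\},\qquad w=xy\,e^{-(x^2+y^2)/2}.
\]
A curve in $Q$ generates a hypersurface invariant under the torus $T^2$. This hypersurface is a self-shrinker exactly when the curve is a geodesic of $w^2(dx^2+dy^2)$ (see \cite{HL,Mc}). In Euclidean arc length, the equations are
\begin{equation}\label{eq:ode}
\dot x=\cos\theta,\qquad \dot y=\sin\theta,\qquad
\dot\theta=\Big(\frac1y-y\Big)\cos\theta-\Big(\frac1x-x\Big)\sin\theta .
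\end{equation}
In polar coordinates $(\rho,\varphi)$, with $\alpha=\theta-\varphi$, they become
\begin{equation}\label{eq:polar}
\dot\rho=\cos\alpha,\qquad \rho\dot\varphi=\sin\alpha,\qquad
\dot\alpha=\Big(\rho-\frac3\rho\Big)\sin\alpha+\frac{2\cot2\varphi}{\rho}\cos\alpha .
\end{equation}
The circle $\rho=\sqrt3$, the line $y=1$ and the diagonal $x=y$ are solutions. Reflection in the diagonal maps solutions to solutions.

For $a>0$, let $\gamma_a$ be the solution which leaves $(a,0)$ perpendicularly to the $x$-axis. Near the axis it is the graph $x=f(y)$ of the solution of
\[
\frac{f''}{1+f'^2}=\Big(y-\frac1y\Big)f'-f+\frac1f,\qquad f(0)=a,\quad f'(0)=0.
\]
By the usual power series argument, $f$ is even in $y$ and analytic in $(y,a)$. Hence an initial arc of $\gamma_a$ generates a smooth solid torus. At $(a,0)$ we have $\dot\theta=\frac12(a-1/a)$ and $\dot\alpha=\frac12(a-3/a)$.

Let $G_q$ be the group generated by the circle action of Theorem \ref{thm} and complex conjugation, and put $\tau=q\theta_1-\theta_2\in\Sp^1=\R/2\pi\Z$. In $\{z_1z_2\neq0\}$, a $G_q$-invariant hypersurface is the preimage of a surface in $Q\times\Sp^1$ which is symmetric under $\tau\mapsto-\tau$. The orbit space has the metric
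\begin{equation}\label{eq:quot}
dx^2+dy^2+\ell^2d\tau^2,\qquad \ell^{-2}=\frac{q^2}{x^2}+\frac1{y^2},
\end{equation}
and the orbits have length $2\pi xy/\ell$. Therefore $H+\langle X,\nu\rangle$ is the weighted mean curvature of this surface for the density $w/\ell$.

The last ingredient is the existence of saddle towers. We give $\R^2\times\Sp^1$ the flat product metric.

\begin{lemma}[\cite{JS,K,PT}]\label{lem:tower}
Let the unit vectors $u_1,\dots,u_{2k}$ be the successive edges of a convex polygon, where consecutive edges may be collinear. Number the $2k$ vertices in order. Assume that every segment through the interior which joins vertices of opposite parity is longer than $1$. Then there is a properly embedded minimal surface $M\subset\R^2\times\Sp^1$, with unit normal $N=(N_1,N_2,N_3)$, such that:
\begin{enumerate}
\item $M$ is conformally a sphere with $2k$ punctures, and $N$ extends smoothly over the punctures.
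\item $M$ is symmetric under $\tau\mapsto-\tau$. The compactified half $D=\overline{M\cap\{0\le\tau\le\pi\}}$ is a closed disk, with $N_3>0$ in the interior and $N_3=0$ on $\partial D$.
\item For some $r_0$, the ends of $M$ are, in cyclic order, the graphs
\[
E_i=\{(ru_i+(\beta_i+h_i(r,\tau))n_i,\ \tau):r\ge r_0,\ \tau\in\Sp^1\}.
\]
Here $n_i\perp u_i$ is the limit of $N$ on $E_i$, $\beta_i$ is a constant, and $h_i$ and all its derivatives are $O(e^{-r})$.
\item If $i\neq j$ and $u_i=u_j$, then $\beta_in_i\ne\beta_jn_j$.
\end{enumerate}
\end{lemma}

The half $D$ is the conjugate of the minimal graph over the polygon with boundary values $+\infty$ and $-\infty$ on alternate edges. The case of collinear edges is treated in \cite{PT}. Our hypothesis implies the conditions of Jenkins and Serrin \cite{JS} for this graph to exist. Indeed, on an inscribed polygon the numbers of $+\infty$ edges and $-\infty$ edges differ by at most the number of its diagonal sides which join vertices of opposite parity. That number is less than the total length of its diagonal sides.

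Property (4) follows from embeddedness. If it failed, the difference of two ends would be a positive $O(e^{-r})$ solution of an elliptic equation $\Delta+O(e^{-2r})$ without zeroth order term. The maximum principle, with the subsolution $e^{-r/2}$, excludes this.

\section{Behavior near the known solutions}

The aim of this section is the following equilibrium configuration.

\begin{proposition}\label{prop:star}
For every sufficiently large integer $m$, there are $a_*<\sqrt3<b_*$ such that $\gamma_{a_*}$ and $\gamma_{b_*}$ first reach the diagonal at the same point $P_*$. Call their arcs up to $P_*$, and the mirror images of these arcs, the \emph{short} and the \emph{long} arcs respectively. Then:
\begin{enumerate}
\item The four arcs are embedded and meet only at $P_*$. There $\gamma_{a_*}$ has $0<\alpha<\pi/2$, and $\gamma_{b_*}$ has $\pi/2<\alpha<\pi$.
\item The curves $\gamma_a$ with $a$ near $a_*$ foliate a neighborhood in $\overline Q$ of the whole short arc of $\gamma_{a_*}$. The curves $\gamma_b$ with $b$ near $b_*$ foliate a neighborhood of $P_*$.
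\item For $P$ near $P_*$, follow the four arcs to nearby arcs ending at $P$, using (2). Let $F(P)$ be the sum of the unit vectors in which they leave $P$, with each short arc counted $m$ times. Then $F(P_*)=0$ and $DF(P_*)$ is invertible.
\end{enumerate}
\end{proposition}

When $\gamma_a$ reaches the diagonal, we write $\bar\rho(a)$ and $\bar\alpha(a)$ for the values of $\rho$ and $\alpha$ at the first such point. The crossing is transversal, because the diagonal is a solution. So $\bar\rho$ and $\bar\alpha$ are analytic. Moreover
\begin{equation}\label{eq:reg}
(\bar\rho'(a),\bar\alpha'(a))\ne(0,0),
\end{equation}
since otherwise the normal Jacobi field of the family $\gamma_a$ would vanish identically, whereas it is nonzero on the axis.

\subsection{Behavior near the round sphere}
For $a$ near $\sqrt3$, write $\gamma_a$ as $\rho=\rho(\varphi;a)$. As in \cite{DK,CLW1}, we linearize at the sphere.

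\begin{lemma}\label{lem:sphere}
The function $j=\partial_a\rho(\,\cdot\,;\sqrt3)$ is positive on $[0,\pi/4]$, and $j'(\pi/4)<0$. In particular, $\bar\rho'(\sqrt3)>0$ and $(\cos\bar\alpha)'(\sqrt3)<0$.
\end{lemma}

\begin{proof}
By \eqref{eq:polar}, $(\sin2\varphi\,j')'=-6\sin2\varphi\,j$ and $j(0)=1$. The function $Y=\cos2\varphi$ solves the same equation with $8$ in place of $6$. Hence
\[
\big(\sin2\varphi\,(j'Y-jY')\big)'=2\sin2\varphi\,jY .
\]
If $j$ had a first zero $\varphi_1\le\pi/4$, integration over $[0,\varphi_1]$ would give $j'(\varphi_1)Y(\varphi_1)>0$, which is impossible. Thus $j>0$, and $j'(\pi/4)=-6\int_0^{\pi/4}j\sin2\varphi\,d\varphi<0$. The last assertion follows from $\cot\alpha=\rho_\varphi/\rho$.
\end{proof}

\subsection{Behavior near the cylinder}
Let $\mathcal R=\{\rho>\sqrt3,\ 0<\varphi<\pi/4\}$, and let $P_0$ be the point where the circle meets the diagonal. In $\mathcal R$, equation \eqref{eq:polar} gives $\dot\alpha>0$ when $\alpha=\pi/2$, and $\dot\alpha<0$ when $\alpha=\pi$. So for $b>\sqrt3$, the curve $\gamma_b$ has $\pi/2<\alpha<\pi$ as long as it stays in $\mathcal R$. Thus $\rho$ decreases, $\varphi$ increases, and $\gamma_b$ leaves $\mathcal R$ after finite length.

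The exit is transversal, through the circle or the diagonal. Let $\mathcal B$ be the set of $b>\sqrt3$ for which the exit point lies on the diagonal, $P_0$ included. Then $\mathcal B$ is closed in $(\sqrt3,\infty)$, and
\begin{equation}\label{eq:obtuse}
\pi/2<\bar\alpha(b)<\pi\qquad\text{for }b\in\mathcal B.
\end{equation}
Here $\bar\alpha=\pi/2$ is excluded by $\dot\alpha>0$ if $\bar\rho>\sqrt3$, and by uniqueness of the circle if $\bar\rho=\sqrt3$.

For large $b$ the curve $\gamma_b$ approaches the line $y=1$, like the caps studied in \cite{ADS,Pk}. We need only the following consequence.

\begin{lemma}\label{lem:cyl}
The set $\mathcal B$ is bounded.
\end{lemma}

\begin{proof}
Put $\psi=\pi-\theta$, so that $\dot x=-\cos\psi$, $\dot y=\sin\psi$ and $|\psi|<\pi/2$ in $\mathcal R$. The curvature is
\[
\kappa=-\dot\psi=\Big(x-\frac1x\Big)\sin\psi-\Big(\frac1y-y\Big)\cos\psi .
\]
With $g(y)=ye^{-y^2/2}$, the quantity $E=g(y)\cos\psi$ satisfies $\dot E=g(y)(x-1/x)\sin^2\psi\ge0$ in $\mathcal R$. If $b\in\mathcal B$, then $y\ge\sqrt{3/2}$ at the exit point. Hence $E\le g(\sqrt{3/2})<g(1)$ on the whole arc. We contradict this for large $b$ by finding a point where $(y,\psi)=(1,0)+O(1/b)$.

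Follow $\gamma_b$ until the first time that $x=2$, $\psi=0$ or $y=x$. Initially $\kappa>0$. At an interior zero of $\kappa$ we would have $\dot\kappa=(y^{-2}-x^{-2})\sin\psi\cos\psi>0$. So $\kappa>0$ inside this arc. Thus $\psi$ decreases, and $\tan\psi\le y/(b-x)$.

Where $y\ge1$ we have $-\dot\psi\ge(x-1/x)\dot y$. Therefore $y\le1+O(1/b)$ while $x\ge b/2$. If the arc reaches $x=b/2$, then $\psi=O(1/b)$ from there on, and the same inequality shows that $y\le1+O(1/b)$ on the rest of the arc. In particular, the arc does not end on the diagonal.

At its endpoint, either $\psi=0$, or $x=2$ and $\psi=O(1/b)$. In both cases $\kappa\ge0$ gives $y\ge1-O(1/b)$. This is the required point.
\end{proof}

By Lemma \ref{lem:sphere}, $\mathcal B$ contains an interval $(\sqrt3,\sqrt3+\delta')$. By Lemma \ref{lem:cyl}, there is a largest $b_0$ with $(\sqrt3,b_0]\subset\mathcal B$. Exit through the open diagonal ray is an open condition, so $\gamma_{b_0}$ exits through $P_0$.

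Arbitrarily close to $b_0$ there are $b>b_0$ outside $\mathcal B$, and these have $\bar\rho(b)<\sqrt3$. On the other hand $\bar\rho\ge\sqrt3$ on $(\sqrt3,b_0]$. By analyticity, $\bar\rho'<0$ in a punctured neighborhood of $b_0$.

For $b$ near $b_0$, let $a(b)$ be the number near $\sqrt3$ with $\bar\rho(a(b))=\bar\rho(b)$. It is analytic in $b$ by Lemma \ref{lem:sphere}.

\begin{lemma}\label{lem:ratio}
The function $S(b)=\sin\bar\alpha(b)/\sin\bar\alpha(a(b))$ is not constant near $b_0$.
\end{lemma}

\begin{proof}
Suppose that $S\equiv C$. Then $C=\sin\bar\alpha(b_0)<1$. By \eqref{eq:reg} and \eqref{eq:obtuse}, both
\[
\mathbf c(b)=(\bar\rho(b),\sin\bar\alpha(b))\quad\text{and}\quad\tilde{\mathbf c}(a)=(\bar\rho(a),C\sin\bar\alpha(a))
\]
are regular analytic curves on $(\sqrt3,b_0)$. For $a$ slightly larger than $\sqrt3$ we have $\tilde{\mathbf c}(a)=\mathbf c(B(a))$, where $B$ is the inverse of $b\mapsto a(b)$.

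Extend $B$ to a maximal interval $(\sqrt3,a_1)$ on which it is analytic, $B'<0$, $B(a)>a$, and this identity holds. The limit $b_1=B(a_1^-)$ satisfies $\sqrt3<a_1\le b_1<b_0$ and $\tilde{\mathbf c}(a_1)=\mathbf c(b_1)$. Since $C\neq1$, we have $b_1>a_1$. Two regular analytic arcs which agree on one side of a point agree near that point. So $B$ extends beyond $a_1$, a contradiction.
\end{proof}

\noindent{\it Proof of Proposition \ref{prop:star}.}
The function
\[
\mu(b)=-\frac{\cos\bar\alpha(b)}{\cos\bar\alpha(a(b))}
\]
is meromorphic near $b_0$. By Lemma \ref{lem:sphere} and \eqref{eq:obtuse}, it tends to $+\infty$ as $b\downarrow b_0$. For large $m$, let $b_*>b_0$ be the solution of $\mu(b_*)=m$ near $b_0$, and put $a_*=a(b_*)<\sqrt3$. Then $b_*\to b_0$ as $m\to\infty$. Each of $\bar\rho'$, $\mu'$ and $S'$ has no zero in a punctured neighborhood of $b_0$, so all three are nonzero at $b_*$.

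The arcs of $\gamma_{a_*}$ and $\gamma_{b_*}$ are graphs over $\varphi\in[0,\pi/4]$. As $m\to\infty$ they converge in $C^1$ to the circle and to $\gamma_{b_0}$, which meet only at $P_0$, and transversally. This proves (1). Statement (2) follows from $j>0$ and $\bar\rho'(b_*)\ne0$.

Let $\alpha_s(\rho,\varphi)$ and $\alpha_l(\rho,\varphi)$ be the angles $\alpha$ of the two foliations near $P_*$, and put
\[
A_1=m\cos\alpha_s+\cos\alpha_l,\qquad A_2=m\sin\alpha_s+\sin\alpha_l .
\]
In the polar frame,
\[
-F=\big(A_1(\rho,\varphi)+A_1(\rho,\tfrac\pi2-\varphi)\big)e_\rho+\big(A_2(\rho,\varphi)-A_2(\rho,\tfrac\pi2-\varphi)\big)e_\varphi .
\]
On the diagonal, $A_1=(m-\mu)\cos\alpha_s$. Hence $F(P_*)=0$ and $\partial_\rho A_1(P_*)\neq0$. The Jacobian matrix of $-F$ at $P_*$ is diagonal, with entries $2\partial_\rho A_1$ and $2\partial_\varphi A_2$.

On the diagonal, \eqref{eq:polar} gives $\partial_\varphi\alpha=\rho^2-3-\rho\,\partial_\rho\log\sin\alpha$ for both foliations. Since $m\cos\alpha_s=-\cos\alpha_l$ at $P_*$, we obtain
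\[
\partial_\varphi A_2=\cos\alpha_l\,\partial_\varphi(\alpha_l-\alpha_s)=-\rho\cos\alpha_l\;\partial_\rho\log\frac{\sin\alpha_l}{\sin\alpha_s}.
\]
This is nonzero because $S'(b_*)\ne0$. \qed

\section{Behavior near the saddle tower}

Fix $m\geq2$ as in Proposition \ref{prop:star}, and put $k=m+1$. From now on constants may depend on $m$ but not on $q$, and $o(1)$ refers to $q\to\infty$.

List the arcs in cyclic order around $P_*$, starting with the two long arcs and repeating each short arc $m$ times. Let $u_1,\dots,u_{2k}$ be the directions in which they leave $P_*$. These vectors are the edges of a convex kite with sides $1,1,m,m$. Its vertices are $je$ and $je'$ for $0\le j\le m$, where $e\neq e'$ are unit vectors, and a tip $T$ at distance $1$ from $me$ and $me'$. We have
\[
|ie-je'|>|i-j|\quad(i,j\ge1),\qquad |T-je|>m-j-1\quad(j<m).
\]
So Lemma \ref{lem:tower} applies and gives a tower $M$. Note that $u_1$ and $u_2$ are linearly independent.

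We set $r=r_0$ on $M\setminus\bigcup E_i$, and choose the following objects, all symmetric under $\tau\mapsto-\tau$:
\begin{itemize}
\item a vector field $V$ along $M$ with $\langle V,N\rangle>0$ and $V=n_i$ on $E_i$;
\item cutoff functions $\chi_i(r)$ supported in $E_i$, with $\chi_i=1$ for $r\ge r_0+1$;
\item $W_j=\chi_0N_j$ for $j=1,2$, where $\chi_0\ge0$ is smooth, not identically zero, and supported in $M\setminus\bigcup E_i$.
\end{itemize}
Since $N_1$ and $N_2$ are linearly independent on every open set, the matrix $\big(\int_MW_jN_l\big)_{j,l=1,2}$ is positive definite.

\subsection{The family of hypersurfaces}
Let $x_*$ be the first coordinate of $P_*$, and put $\eps=x_*/q$. For $P$ near $P_*$, introduce coordinates $\zeta\in\R^2$ by $(x,y)=P+\eps\zeta$. After rescaling, the metric \eqref{eq:quot} and the density become
\begin{equation}\label{eq:scaled}
|d\zeta|^2+\sigma^{-2}d\tau^2\quad\text{and}\quad\sigma w,\qquad\text{where }\sigma=\Big(\frac{x_*^2}{x^2}+\frac{\eps^2}{y^2}\Big)^{1/2}.
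\end{equation}
For bounded $\zeta$, these are smooth in $(\eps,P,\zeta)$ up to $\eps=0$. At $(\eps,P)=(0,P_*)$ they are the flat metric and a constant.

Let $L_i$ be the length of the $i$-th arc. For $Z$ near $P_*$, let $\Gamma_i(s;Z)$, $0\le s\le L_i$, be the corresponding arc from $Z$ to the axis, parametrized with constant speed. Let $n_i(s;Z)$ be its unit normal with $n_i(0;P_*)=n_i$. Let $\tilde h_i$ be $h_i$, cut off on an interval of length one so that it vanishes for $r\ge L_i/(2\eps)$.

Take $t\in\R^{2k}$ with $t_1=t_2=0$, and put $Z_i=P+\eps(\beta_i+t_i)n_i$. Given a function $v$, define a map as follows.
\begin{itemize}
\item On $M\cap\{r\le r_0\}$ it is $p\mapsto p+v(p)V(p)$, in the coordinates $(\zeta,\tau)$.
\item For $r_0+1\le r\le L_i/\eps$ it is the \emph{$i$-th wing}
\begin{equation}\label{eq:wing}
(r,\tau)\mapsto\big(\Gamma_i(\eps r;Z_i)+\eps(\tilde h_i+v)\,n_i(\eps r;Z_i),\ \tau\big).
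\end{equation}
\item For $r_0\le r\le r_0+1$ it is the combination of these two formulas with weights $1-\chi_i$ and $\chi_i$.
\end{itemize}

Lift this map to $\R^4$. Each wing becomes a normal graph over the smooth solid torus generated by $\Gamma_i(\cdot\,;Z_i)$. We identify this solid torus with the one for $Z=P_*$ through $(r,\theta_1,\theta_2)$, which is a smooth identification also on the core circle $r=L_i/\eps$. We obtain a family of $G_q$-equivariant immersions of a fixed compact $3$-manifold $\Sigma^q$, on which $v$ is a $G_q$-invariant function. We choose the normal $\nu$ which is close to $N$ on the tower, and put
\[
\F(P,t,v)=\eps\,(H+\langle X,\nu\rangle).
\]

Give $\Sigma^q$ the metric induced at $(P,t,v)=(P_*,0,0)$, multiplied by $\eps^{-2}$. These metrics have uniformly bounded geometry. Choose $\sigma_0\in(0,1]$ with $x_*/x\ge\sigma_0$ on the four arcs, put $\delta=\sigma_0/8$, and define
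\[
\|v\|_j=\sup_{p\in\Sigma^q}e^{\delta r(p)}\|v\|_{C^{j,1/2}(B_1(p))}.
\]
Let $\mathcal X^0$ be the space of invariant $C^{0,1/2}$ functions. Let $\mathcal X^2$ be the space of invariant $C^{2,1/2}$ functions \emph{which vanish on the $2k$ core circles}. Each core circle is one orbit, so these are $2k$ linear conditions.

\begin{proposition}\label{prop:reduce}
There are $\eta_0,C>0$ such that, for large $q$ and $|P-P_*|\le\eta_0$, there are $t$, $v\in\mathcal X^2$ and $c\in\R^2$, depending continuously on $P$, with
\[
\F(P,t,v)=c_1W_1+c_2W_2,\qquad |t|+\|v\|_2+|c|\le C|P-P_*|+o(1).
\]
\end{proposition}

We need three lemmas. Let $J=\Delta_M+|A_M|^2$ be the Jacobi operator of $M$. On the solid torus generated by $\Gamma_i(\cdot\,;P_*)$, the linearization of \eqref{eq:main} is $\Delta-\langle X,\nabla\rangle+U$ with $U=|A|^2+1$. After multiplication by $\eps^2$, it acts on invariant functions as
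\begin{equation}\label{eq:Li}
\mathcal L_iv=\frac1w(wv_r)_r+\sigma^2v_{\tau\tau}+\eps^2Uv .
\end{equation}

\begin{lemma}\label{lem:F}
On a neighborhood of $(P_*,0,0)$ of fixed size, $\F$ is a $C^2$ map into $\mathcal X^0$, with first and second derivatives bounded independently of $q$. At $(P_*,0,0)$:
\begin{enumerate}
\item $\|\F\|_0=o(1)$;
\item on each region $r\le R$, the operator $D_{(t,v)}\F$ converges smoothly to
\[
(t,v)\mapsto J\big(\langle V,N\rangle(v+\textstyle\sum_it_i\chi_i)\big);
\]
\item on the $i$-th wing, the coefficients of $D_v\F-\mathcal L_i$ and their derivatives are $O(e^{-r}+\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each region $r\le R$, the map written in the coordinates $(\zeta,\tau)$ is smooth in $(\eps,P,t)$ up to $\eps=0$, and affine in $v$. At $(\eps,P)=(0,P_*)$ it equals $p\mapsto p+(v+\sum t_i\chi_i)V$. Together with \eqref{eq:scaled}, this gives (2), the uniform bounds for $r\le R$, and the smooth convergence $\F(P_*,0,0)\to0$ there.

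On the $i$-th wing, $\F$ is a smooth function of the point, of $Z_i$, and of the $2$-jet of $\tilde h_i+v$. Its derivatives are bounded uniformly in $q$, because the solid tori form a fixed smooth family which is then magnified. This function vanishes when the $2$-jet vanishes, because the solid tori are self-shrinkers. The uniform bounds in the weighted norms follow. So does (3), since $\tilde h_i=O(e^{-r})$ and $Z_i=P_*+O(\eps)$. Finally $\F(P_*,0,0)=O(e^{-r})$ with all derivatives, and $\delta<1$, which gives (1).
\end{proof}

\subsection{The linearized equation}
The next lemma is essentially known \cite{CR,PT}. We include a proof, which uses the conjugation of Jacobi fields from \cite{MR}.

\begin{lemma}\label{lem:jac}
A bounded solution of $Jf=0$ on $M$ which is even in $\tau$ is a linear combination of $N_1$ and $N_2$.
\end{lemma}

\begin{proof}
The equation $\Delta f+|dN|^2f=0$ is conformally invariant, so $f$ extends smoothly over the punctures. The components of $N$ solve the same equation. Orient $D$ so that $*dN=N\times dN$. The $\R^3$-valued form $N*df-f*dN$ is closed, so it equals $dY$ for some $Y:D\to\R^3$.

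The functions $f,N_1,N_2$ have zero normal derivative on $\partial D$. So $Y_1$ and $Y_2$ are constant there, and we take these constants to be $0$. Then $f^*=\langle Y,N\rangle$ vanishes on $\partial D$. From
\[
df^*=*df+\langle Y,dN\rangle
\]
we get $\Delta f^*+|dN|^2f^*=0$. As $N_3$ is a positive solution of this Dirichlet problem, $f^*$ is a multiple of $N_3$. After adding a constant to $Y_3$, we have $f^*=0$.

It follows that $df=\langle Y,*dN\rangle=\langle Y\times N,dN\rangle$. Since $Y\perp N$, this gives $Y\times dN=-N\,df$. Also $dY\times N=-f\,dN$. Hence the vector $e=fN+Y\times N$ is constant, and $f=\langle e,N\rangle$. Evenness forces $e_3=0$.
\end{proof}

\begin{lemma}\label{lem:wing}
There is a constant $C$ with the following property. Let $R\ge r_0+1$, let $q$ be large, and let $v\in\mathcal X^2$. Then at every point $p$ of the $i$-th wing with $r(p)\ge R+3$,
\[
e^{\delta r(p)}\|v\|_{C^{2,1/2}(B_1(p))}\le CK,\qquad K=\|\mathcal L_iv\|_{0,\{r\ge R\}}+e^{\delta R}\sup_{r=R}|v| .
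\]
The constant $C$ does not depend on $R$.
\end{lemma}

\begin{proof}
Put $\Lambda=L_i/\eps$. Let $\bar v(r)$ be the mean of $v$ over $\tau$, and let $\xi(r)^2$ be the mean of $(v-\bar v)^2$. Both $\bar v$ and $\xi$ vanish at $r=\Lambda$, and so does $w\bar v_r$.

Along the arc, $w$ is comparable to $L_i-s$, so $w(r')\le Cw(r)$ for $r'\ge r$. Averaging \eqref{eq:Li} and integrating from $\Lambda$ gives
\[
|\bar v_r(r)|\le C\int_r^\Lambda\big(Ke^{-\delta r'}+\eps^2|\bar v|\big)\,dr' .
\]
A second integration yields $\sup e^{\delta r}|\bar v|\le C(K+\eps^2\sup e^{\delta r}|\bar v|)$. Thus $|\bar v|\le CKe^{-\delta r}$.

Where $\xi>0$, equation \eqref{eq:Li} and the Poincar\'e inequality on $\Sp^1$ give
\[
\mathcal D\xi:=\frac1w(w\xi_r)_r-(\sigma^2-\eps^2U)\xi\ge-Ke^{-\delta r}.
\]
For large $q$ we have $\sigma\ge\sigma_0$ and $|w_r/w|\le\eps(1/x+1/y+\rho)\le2\sigma$. Hence
\[
\mathcal De^{-\delta r}\le(\delta^2+2\delta\sigma+\eps^2U-\sigma^2)e^{-\delta r}\le-\tfrac12\sigma_0^2e^{-\delta r}.
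\]
The maximum principle on $[R,\Lambda]$ gives $\xi\le CKe^{-\delta r}$.

For $0\le\vartheta\le2\pi$, the isometry $I_\vartheta(z_1,z_2)=(e^{i\vartheta/q}z_1,z_2)$ preserves $r$ and shifts $\tau$ by $\vartheta$. It moves points by a bounded distance in the rescaled metric. So $B'=\bigcup_\vartheta I_\vartheta^{-1}B_2(p)$ has bounded volume, and
\[
\int_{B_2(p)}v^2\le\frac1{2\pi}\int_0^{2\pi}\!\!\int_{B'}(v\circ I_\vartheta)^2\,d\vartheta=\int_{B'}(\bar v^2+\xi^2)\le CK^2e^{-2\delta r(p)} .
\]
The interior Schauder estimate on the smooth solid torus completes the proof.
\end{proof}

\noindent{\it Proof of Proposition \ref{prop:reduce}.}
Consider the operator
\[
\mathcal A(t,v,c)=D_{(t,v)}\F|_{(P_*,0,0)}(t,v)-c_1W_1-c_2W_2,
\]
which maps $\R^{2k-2}\times\mathcal X^2\times\R^2$ to $\mathcal X^0$. On the space of all invariant $C^{2,1/2}$ functions, the scalar elliptic operator $D_v\F$ has index zero. We have imposed $2k$ conditions and added $2k$ unknowns, so $\mathcal A$ has index zero. We claim that
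\begin{equation}\label{eq:apriori}
|t|+\|v\|_2+|c|\le C\|\mathcal A(t,v,c)\|_0\qquad\text{for large }q.
\end{equation}

Otherwise there is a sequence with $q\to\infty$, $|t|+\|v\|_2+|c|=1$ and $\|\mathcal A(t,v,c)\|_0\to0$. A subsequence converges locally in $C^2$ to a limit $(t,v,c)$ on $M$, where $v$ is even and $|v|+|\nabla v|\le Ce^{-\delta r}$. By Lemma \ref{lem:F}(2), the function $f=\langle V,N\rangle(v+\sum t_i\chi_i)$ satisfies
\[
Jf=c_1W_1+c_2W_2 .
\]
Multiply by $N_l$ and integrate by parts. The boundary terms vanish, since $f$ and $N_l$ are bounded and their gradients decay exponentially. This gives $c=0$.

By Lemma \ref{lem:jac}, $f=\langle e,N\rangle$ with $e\in\R^2$. Taking limits along the ends gives $t_i=\langle e,n_i\rangle$. Since $t_1=t_2=0$ and $n_1,n_2$ are independent, $e=0$. So the limit is zero.

Along the subsequence, therefore, $t\to0$ and $c\to0$. By the Schauder estimate, $v\to0$ in $C^{2,1/2}$ on each region $r\le R$. Lemma \ref{lem:F}(3) gives $\|\mathcal L_iv\|_{0,\{r\ge R\}}\le Ce^{-R}+o(1)$. Lemma \ref{lem:wing} then gives $1\le Ce^{-R}+o(1)$, which is false for large $R$. This proves \eqref{eq:apriori}.

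Hence $\mathcal A$ is invertible, with uniformly bounded inverse. By Lemma \ref{lem:F}, $\|\F(P,0,0)\|_0\le C|P-P_*|+o(1)$, and the second derivatives of $\F$ are uniformly bounded. The contraction mapping principle now gives the proposition. \qed

\section{Proof of the theorem}

\noindent{\it Proof of Theorem \ref{thm}.}
Let $\Sigma(P)$ be the immersed hypersurface given by Proposition \ref{prop:reduce}.

\medskip\noindent{\it Step 1. There is $\eta\in(0,\eta_0]$ such that $\Sigma(P)$ is embedded for $|P-P_*|\le\eta$ and large $q$.}

Each wing is a small normal graph over an embedded solid torus, so it is embedded. We first show that the parts $r\ge R$ of the wings are pairwise disjoint when $R$ is large.

Suppose that two wings belong to different arcs. The arcs meet only at $P_*$, in distinct directions. So points of these wings with parameters $r$ and $r'$ have projections to $\overline Q$ at distance at least $\eps(C^{-1}(r+r')-C)$.

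Suppose that wings $i\ne j$ belong to the same short arc. Let $\mathsf a$ be the parameter of the foliation in Proposition \ref{prop:star}(2), a smooth function with nonzero gradient near that arc. For small $\eta$ and large $q$, Lemma \ref{lem:tower}(4) gives $|\mathsf a(Z_i)-\mathsf a(Z_j)|\ge\eps/C$. By \eqref{eq:wing}, $|\mathsf a-\mathsf a(Z_i)|\le C\eps e^{-\delta r}$ on the $i$-th wing, and similarly on the $j$-th wing. So in both cases the parts $r\ge R$ are disjoint.

Next choose $R'$ so large that points with $r\ge R'$ project farther from $P$ than all points with $r\le R$. For small $\eta$ and large $q$, the quotient of the part $r\le R'$ is $C^2$-close to a compact piece of the embedded surface $M$. So this part is embedded too, and Step 1 follows.

\medskip\noindent{\it Step 2. There is $P$ with $|P-P_*|<\eta$ and $c(P)=0$.}

Let $\mathcal S$ be the quotient of the part $r\le\eps^{-1/2}$, with the metric and density \eqref{eq:scaled}, and let $\mathbf n$ be its outward conormal. For a constant vector $e\in\R^2$, the first variation formula reads
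\[
\int_{\mathcal S}\F\,\langle\nu,e\rangle\,\sigma w=\int_{\partial\mathcal S}\langle\mathbf n,e\rangle\,\sigma w-\int_{\mathcal S}\big(\operatorname{div}_{\mathcal S}e+\partial_e\log(\sigma w)\big)\sigma w .
\]
In the last integral the integrand is $O(\eps)$ and the area is $O(\eps^{-1/2})$. The $i$-th boundary circle has length $2\pi/\sigma(P)+o(1)$. Up to an error $o(1)$, its conormal is the direction in which $\Gamma_i(\cdot\,;P)$ leaves $P$.

The left side equals $\langle\mathsf B(P)c(P),e\rangle$ for a matrix $\mathsf B(P)$ which is continuous in $P$. After decreasing $\eta$, this matrix is close to $w(P_*)\big(\int_MW_jN_l\big)$, and hence invertible. We obtain
\[
\mathsf B(P)\,c(P)=2\pi\,w(P)\,F(P)+o(1),\qquad\text{uniformly for }|P-P_*|\le\eta .
\]
By Proposition \ref{prop:star}(3), $F$ has degree $\pm1$ on the circle $|P-P_*|=\eta$ when $\eta$ is small. For large $q$ the same is true of $c$, so $c$ has a zero $P$ in the disk.

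We put $\Sigma_{m,q}=\Sigma(P)$. It is an embedded self-shrinker, and it is smooth by elliptic regularity. The part $r\le r_0+1$ has area $O(\eps)$, and the wings are small graphs over solid tori from a fixed compact family. This gives the bounds on the diameter and the Gaussian area.

Now fix $q$, and apply the contraction argument of Proposition \ref{prop:reduce} to $\F-\eps\lambda$. For small $|\lambda|$, the solution depends continuously on $(P,\lambda)$. Embeddedness and the degree of $c$ are unchanged, so we obtain an embedded $\lambda$-hypersurface diffeomorphic to $\Sigma_{m,q}$.

\medskip\noindent{\it Step 3. The topology.}

The orbit space of $\Sigma_{m,q}$ is $M$ with its $2k$ punctures filled in, which is a sphere. The action is free where $z_1\neq0$, and it has isotropy group $\Z/q$ where $z_1=0$. So the exceptional fibers are the core circles of the $m+1$ wings which end on the $y$-axis.

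Let $M_0=M\cap\{r\le r_0+1\}$, a sphere with $2k$ holes. The map
\[
(x,y,\tau,\vartheta)\mapsto(xe^{i\vartheta},ye^{i(q\vartheta-\tau)})
\]
identifies the corresponding part of $\Sigma_{m,q}$ with $M_0\times\Sp^1$. Its first homology is generated by the fiber $f$ and the oriented boundary circles $d_1,\dots,d_{2k}$ of $M_0$, with the single relation $\sum d_i=0$.

On the $i$-th boundary torus, let $\mu_1$ and $\mu_2$ be the classes of the $\theta_1$-circle and the $\theta_2$-circle. Then
\[
f=\mu_1+q\mu_2,\qquad d_i=\varsigma_i\mu_2,\qquad\varsigma_i=\pm1 .
\]
Since $\Sigma_{m,q}$ separates $\R^4$, the sectors between consecutive wings lie alternately inside and outside it. So the signs $\varsigma_i$ alternate.

A wing ending on the $x$-axis kills $\mu_2$, giving the relation $d_i=0$. A wing ending on the $y$-axis kills $\mu_1$, giving $q\varsigma_id_i=f$. The wings of the second kind are consecutive. Writing $e_0,\dots,e_m$ for their classes $\varsigma_id_i$, we find
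\[
H_1(\Sigma_{m,q};\Z)=\Big\langle\,e_0,\dots,e_m\ \Big|\ qe_0=\dots=qe_m,\ \ \sum_{j=0}^m(-1)^je_j=0\,\Big\rangle .
\]
Put $g_j=e_j-e_0$ for $1\le j\le m$. The first relations say that $qg_j=0$. As $m$ is even, the last relation says that $e_0=-\sum_{j\ge1}(-1)^jg_j$. Hence $H_1(\Sigma_{m,q};\Z)\cong(\Z/q)^m$. \qed

\begin{remark}
The parity of $m$ is used only in the last computation. For large odd $m$, the same proof gives compact embedded self-shrinkers with $H_1\cong\Z\oplus(\Z/q)^{m-1}$. In both cases the base orbifold is hyperbolic, so the examples are aspherical.
\end{remark}

\begin{remark}
The torsion comes from the wings which end on the $y$-axis. An equilibrium configuration with only one such wing would lead to a Seifert fibration with one exceptional fiber and trivial $H_1$, that is, to a non-round embedded self-shrinking $\Sp^3$. We have not found such a configuration.
\end{remark}

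\end{document}
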